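\documentclass{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\sO}{\mathscr O}
\newcommand{\sE}{\mathscr E}
\newcommand{\sA}{\mathscr A}
\newcommand{\sW}{\mathscr W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nvol}{\widehat{\operatorname{vol}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{setting}[thm]{Setting}
\newtheorem{construction}[thm]{Construction}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{Extension of reflexive tensors with optimal pole orders}
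\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Greb, Kebekus and Peternell showed that reflexive differential forms on a locally algebraic log canonical pair extend to a resolution, with logarithmic poles over the non-klt locus. We prove a quantitative version of this theorem, valid for all covariant tensors and without any algebraicity assumption.

Along an exceptional divisor, a tensor of degree $m$ has a pole of order at most $m(1-\theta)$, where $\theta$ is the normalised volume density of the pair at the centre of the divisor. For $p$-forms we obtain a vanishing order that grows linearly with $p$. The pole bound is attained for every rational value of $\theta$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A differential form on the smooth part of a normal complex space becomes meromorphic on a resolution of singularities, and most applications depend on controlling its poles. For the singularities of the Minimal Model Program, such control is provided by the extension theorem of \cite{GKKP}. Greb, Kebekus and Peternell established the following holomorphic version.

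\begin{thm}[{\cite[Thms.~1.2 and 2.12]{GKP}}]\label{thm:GKP}
Let $(X,D)$ be a locally algebraic, analytically log canonical pair, and let $\pi:\wt X\to X$ be a log resolution. Then the pull-back of a section of $\Omega^{[p]}_X(\log\lfloor D\rfloor)$ has at most logarithmic poles, and these lie over the non-klt locus.
\end{thm}

Kebekus and Schnell later proved holomorphic extension for arbitrary complex spaces with rational singularities, along with a logarithmic variant \cite{KS}. Park treated Du~Bois varieties \cite{Park}, and orbifold forms are studied in \cite{Nunez,KRT}. These results concern alternating forms. Other tensors do acquire poles, as the square $du^{\otimes2}$ of a linear form on $\bC^2/\pm1$ shows. For symmetric differentials on $A_n$-singularities, the pole orders are determined in \cite{ADW}.

We show that the poles are governed by Li's normalised volume \cite{Li18}. The \emph{volume density} of an $n$-dimensional pair at a point $x$ is the number $\nvol(x,X,D)/n^n\in[0,1]$. It vanishes exactly on the non-klt locus. It equals $1/|G|$ at the origin of $\bC^n/G$, if $G$ contains no reflections. For a divisor $E\subset\wt X$, let $\theta_E$ be the density at a general point of $\pi(E)$; see Definition~\ref{def:theta}.

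\begin{thm}[Extension with optimal pole orders]\label{thm:intro}
Let $X$ be any normal complex space and $D$ an effective $\bQ$-divisor such that $(X,D)$ is log canonical. Let $\pi:\wt X\to X$ be a resolution, and let $E$ run through its exceptional prime divisors.
\begin{enumerate}
\item Every section of $\bigl(\Omega^{[1]}_X(\log\lfloor D\rfloor)^{\otimes m}\bigr)^{**}$, and more generally every orbifold $m$-tensor of $(X,D)$, pulls back to an orbifold tensor of
\[
\Bigl(\wt X,\ \pi^{-1}_*D+\sum\nolimits_E(1-\theta_E)E\Bigr).
\]
In particular, its pole along $E$ has order at most $m(1-\theta_E)$.
\item The pull-back of a section of $\Omega^{[p]}_X(\log\lfloor D\rfloor)$ is logarithmic along $E$, and has no pole along $E$ if $\theta_E>0$. As a logarithmic form, it vanishes along $E$ to order at least
\[
\bigl\lceil (p-\dim\pi(E))\,\theta_E\bigr\rceil .
\]
\end{enumerate}
\end{thm}

Both assertions follow from a single inequality, Theorem~\ref{thm:main}. The first sentence of (2) contains Theorem~\ref{thm:GKP}. The bound in (1) is attained for every rational value of $\theta_E$. The bound in (2) is attained on cyclic quotient singularities, in all dimensions and in all degrees $p\geq\dim\pi(E)$.

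Two recent results on algebraic klt singularities are closest to ours. Xu and Zhuang \cite[Thm.~1.6]{XZ26} bound the order of a $p$-form from below along Koll\'ar components and along the minimiser of the normalised volume. Theorem~\ref{thm:intro} applies to every exceptional divisor, and their slope argument is one step of our proof. Han \cite{Han} proved the sharp inequality $\nvol\leq n^{n-1}\operatorname{mld}$. This is the case of Theorem~\ref{thm:main} where the tensor is a pluricanonical form and $\pi(E)$ is a point.

\subsection*{Outline of the paper}

\subsubsection*{The extension theorem}
Section~\ref{sec:statement} contains the definitions, the general statement, and the examples that show its sharpness.

\subsubsection*{Leading terms and slopes}
In Section~\ref{sec:slopes} we view the leading term of a tensor along a divisor as a section of a sheaf built from an orbifold cotangent sheaf. Ou's generic nefness theorem \cite{Ou} then gives a preliminary bound: poles are at most logarithmic. As in \cite{GKKP}, the argument passes backwards through the steps of a minimal model program.

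\subsubsection*{The optimal constant}
Section~\ref{sec:proof} proves the theorem. We extract a nearly K-semistable divisor $S$ over $\pi(E)$. Tensors vanish to high order along $S$, and the preliminary bound carries this vanishing over to $E$, at the cost of dividing by the Cartier index of $S$. K-semistability also bounds that index. The quotient of the two estimates is the volume density.

\subsubsection*{Koll\'ar components of formal singularities}
The stable degeneration theorem, which provides $S$, concerns algebraic singularities. Appendix~\ref{sec:app} derives the statement we need for complete local rings.

\subsubsection*{Conventions}
Boundaries of log canonical (lc) and klt pairs are effective $\bQ$-divisors, and these terms have the analytic meaning of \cite[Def.~2.1]{GKP}. Log discrepancies are denoted by $A(\cdot)$. A property holds at a \emph{general} point if it holds outside a set of measure zero.

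\section{The extension theorem for tensors}\label{sec:statement}

\subsection{Tensors and volume densities}

The following notion is due to Campana; compare \cite{CP}.

\begin{defn}[Tensors of a pair]\label{def:tensor}
Let $X$ be a normal complex space and $D$ a divisor with real coefficients in $[0,1]$. An \emph{$m$-tensor of $(X,D)$}, or \emph{orbifold tensor}, is a meromorphic section of $(\Omega^1_X)^{\otimes m}$ with the following property. Let $P\subset X$ be any prime divisor, let $e$ be its coefficient in $D$, and choose coordinates $t,y_2,\dots,y_n$ at a general point of $P=\{t=0\}$. Then the coefficients of the section in the multivalued frame $t^{-e}dt,dy_2,\dots,dy_n$ are locally bounded.
\end{defn}

If $D$ is reduced, these are the sections of $(\Omega^{[1]}_X(\log D)^{\otimes m})^{**}$. Increasing $D$ enlarges the space of tensors.

Let $(R,\fm)$ be the algebraic, analytic or complete local ring of an $n$-dimensional klt pair. For a divisorial valuation $v$ centred at $\fm$, set
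\[
\nvol(v):=A(v)^n\cdot\limsup_{\lambda\to\infty}\frac{n!}{\lambda^n}\operatorname{length}\bigl(R/\{v\geq\lambda\}\bigr),
\qquad \nvol(R,D):=\inf_v\nvol(v).
\]
These numbers do not change under completion.

\begin{defn}[Volume density]\label{def:theta}
Let $(X,D)$ be lc of dimension $n$. Put $\Theta(x):=\nvol(\sO_{X,x},D)/n^n$ if the pair is klt at $x$, and $\Theta(x):=0$ otherwise. If $E$ is an exceptional prime divisor of a resolution $\pi$, let $\theta_E$ be the supremum of all $\theta$ such that $\{x\in\pi(E)\mid\Theta(x)\geq\theta\}$ is dense in some non-empty open subset of $\pi(E)$.
\end{defn}

\begin{rem}\label{rem:theta}
We have $0<\Theta\leq1$ on the klt locus; see Remark~\ref{rem:bounds} for the non-algebraic case. Hence $\theta_E\leq1$. By Baire's theorem, $\theta_E>0$ if and only if $\pi(E)$ is not contained in the non-klt locus. For locally algebraic pairs, $\Theta$ is constructible and lower semicontinuous \cite{Xu20,BL}. In that case $\theta_E$ is both the general value and the maximum of $\Theta$ on $\pi(E)$.
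\end{rem}

\subsection{Statement of the theorem}

A local holomorphic vector field $\xi$ on $\wt X$ that is tangent to $E$ will be called \emph{vertical} if $\xi(f\circ\pi)$ vanishes on $E$ for every local holomorphic function $f$ on $X$.

\begin{thm}[Extension theorem for tensors]\label{thm:main}
Let $(X,D)$ be an lc pair on a normal complex space, $\pi:\wt X\to X$ a resolution, and $E$ an exceptional prime divisor. Let $\sigma$ be an $m$-tensor of $(X,D)$. If $\xi_1,\dots,\xi_m$ are local holomorphic vector fields on $\wt X$ tangent to $E$, and if $a$ of them are vertical, then
\begin{equation}\label{eq:main}
\ord_E\bigl((\pi^*\sigma)(\xi_1,\dots,\xi_m)\bigr)\ \geq\ a\,\theta_E .
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:intro}, assuming Theorem~\ref{thm:main}]
Let $d=\dim\pi(E)$. At a general point of $E$ choose coordinates $(t,y,z)$ such that $E=\{t=0\}$, and such that $z_1,\dots,z_d$ come from $X$ and restrict to coordinates on $\pi(E)$. The fields $t\partial_t$ and $\partial_{y_j}$ are vertical. A term of $\pi^*\sigma$ with $a$ factors $dt$ therefore has a coefficient of order at least $-a(1-\theta_E)$. This is (1).

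Among $p$ distinct members of the frame $t\partial_t,\partial_{y_j},\partial_{z_i}$, at least $p-d$ are vertical. This gives the vanishing order in (2). If $\theta_E>0$, the coefficient of every term that contains $dt/t$ vanishes on $E$, so that there is no pole.
\end{proof}

\begin{rem}[Pluricanonical forms]
A local generator of $\sO_X(r(K_X+D))$ is an $rn$-tensor of $(X,D)$. Its value on $r$ copies of the frame above has order $rA(E)$. So \eqref{eq:main} gives $A(E)\geq(n-d)\theta_E$, which for $d=0$ is the inequality of \cite{Han}. The same tensor shows that log canonicity is necessary once $K_X+D$ is $\bQ$-Cartier, even for the case $a=0$.
\end{rem}

\subsection{Sharpness}

\begin{example}[Cyclic quotients]
Let $\mu_r$ act on $\bC^c$ by scalars, where $c\geq2$. Let $X=\bC^c/\mu_r\times\bC^d$ and $D=0$, and write $u_i$ and $z_j$ for the coordinates of $\bC^c$ and $\bC^d$. Blowing up $\{0\}\times\bC^d$ gives a divisor $E$ with $\theta_E=1/r$ and local coordinates $t=u_1^r$, $y_i=u_i/u_1$, $z_j$. Given $a$, put $l=r\lceil a/r\rceil-a$. The tensor and, for $a\leq c$, the form
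\[
u_1^l\,du_1^{\otimes a},\qquad u_1^l\,du_1\wedge\dots\wedge du_a\wedge dz_1\wedge\dots\wedge dz_d
\]
are invariant. Both have order exactly $\lceil a/r\rceil$ in the frame $dt/t,dy_i,dz_j$. Thus both bounds of Theorem~\ref{thm:intro}, rounded to integers, are attained.
\end{example}

\begin{example}[Every rational density]
Let $\theta=l/r\in[0,1]$, let $X=\bC^n$ and $D=(1-\theta)\{u_1=0\}$. The pair is toric, and its local volume at the origin is
\[
\inf_{w_i>0}\frac{(\theta w_1+w_2+\dots+w_n)^n}{w_1\cdots w_n}=n^n\theta .
\]
Let $E$ be the exceptional divisor of the blow-up of the origin. Then $u_1^l(du_1/u_1)^{\otimes r}$ is an $r$-tensor of $(X,D)$, with a pole of order exactly $r(1-\theta_E)$ along $E$.
\end{example}

\begin{question}
Suppose that $D=0$, that $\pi(E)$ is a point, and that equality holds in \eqref{eq:main} with $a>0$. Is the point a cyclic quotient singularity? We do not settle this here.
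\end{question}

\section{Leading terms and slopes}\label{sec:slopes}

\subsection{Relative tensors}

To keep track of vertical directions, we allow some slots of a tensor to be relative.

\begin{setting}\label{set:rel}
All spaces in this section are normal and carry a holomorphic map $z=(z_1,\dots,z_d)$ to $\bC^d$, where $d=0$ is allowed. Morphisms commute with $z$. An irreducible analytic subset is \emph{horizontal} if $z$ has generic rank $d$ on it. Other irreducible subsets do not meet the general fibre of $z$.

A \emph{tensor of type $(a,b)$} on $Y$ is a meromorphic section $\tau$ of
\[
(\Omega^1_{Y/\bC^d})^{\otimes a}\otimes(\Omega^1_Y)^{\otimes b}.
\]
We identify tensors on bimeromorphic models. At a general point of a horizontal prime divisor $S$ there are coordinates $(t,y,z)$ with $S=\{t=0\}$. Let $v_S(\tau)$ be the least order along $S$ of the coefficients of $\tau$ in the frame $dt/t,dy_j,dz_i$, where the $dz_i$ are omitted in the first $a$ slots. Note that $v_S(\tau^{\otimes r})=r\,v_S(\tau)$.

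We call $\tau$ a \emph{$\Delta$-tensor} if the condition of Definition~\ref{def:tensor} for $(Y,\Delta)$ holds, with the same omission, along every horizontal prime divisor. Along a component $S$ of $\lfloor\Delta\rfloor$, it says that $v_S(\tau)\geq0$.
\end{setting}

We use the negativity lemma in the following form, cf.~\cite[Lem.~3.6.2]{BCHM}.

\begin{lem}\label{lem:neg}
Let $g:Y\to Y'$ be projective and bimeromorphic, $H$ a $g$-ample divisor, and $P\neq0$ an effective, exceptional Cartier divisor. Then $P$ has a component $S$ such that $P\cdot H^{\dim F-1}\cdot F<0$ for the components $F$ of a general fibre of $S\to g(S)$.
\end{lem}

\begin{proof}
Let $q=\dim g(P)$. Near a general point of a $q$-dimensional component of $g(P)$, cut $Y'$ by $q$ general hyperplanes. Then cut $Y$ by $\dim Y-q-2$ general members of a multiple of $H$. On the resulting surface, $P$ restricts to a non-zero exceptional curve. Its self-intersection is negative, and is a positive combination of the numbers in question.
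\end{proof}

\subsection{Adjunction for tensors}

The next lemma allows the boundary to be tangent to $S$, or to have several branches along a divisor of $S$.

\begin{lem}\label{lem:adj}
Let $U$ be a polydisc with coordinates $t,y,w_1,\dots,w_{n-2}$, the $z_i$ being among the $w_j$. Put $S=\{t=0\}$ and $Q=\{t=y=0\}$. Let $(U,S+B)$ be lc, with $B|_S=eQ$, and let $\tau$ be an $(S+B)$-tensor. Then, near a general point of $Q$, the restriction of $\tau$ to $S$, taken as a logarithmic tensor, has bounded coefficients in the frame $dt/t,\ y^{-e}dy,\ dw_j$.
\end{lem}

\begin{proof}
Shrink $U$ around a general point of $Q$. All poles of $\tau$ are then horizontal, and $S+B$ is an equisingular family of plane curves over $Q$. Resolve it by a non-empty sequence $U_1\to U$ of blow-ups along sections over $Q$. Let $\Sigma$ be the reduced preimage of $S+B$.

At every point over $Q$, the form $dt/t$ has non-zero residue along a component of $\Sigma$. After shrinking, $dt/t$ and the $dw_j$ therefore span a trivial subbundle of $\Omega^1_{U_1}(\log\Sigma)$. The quotient is a line bundle $\mathscr L$, which wedge product with these forms identifies with $\omega_{U_1}(\Sigma)$. Write $B=\frac1l\operatorname{div}f$. Log canonicity says that the multivalued section $f^{-1/l}dy$ of $\mathscr L$ is locally bounded.

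Let $U'\to U$ be the normal finite cover given by a root $f^{1/l}$. Let $U_2\to U'$ be a projective resolution that dominates $U_1$. Inside the pull-back of $\Omega^1_{U_1}(\log\Sigma)$ to $U_2$, let $\sW$ be the preimage of $\sO_{U_2}\cdot f^{-1/l}dy$. Both $\sW$ and $\sW/\langle dz_i\rangle$ are successive extensions of trivial line bundles. Along divisors that are not exceptional over $U'$, the bundle $\sW$ is spanned by the frames of Definition~\ref{def:tensor}. Hence $\tau$ is a meromorphic section of
\[
(\sW/\langle dz_i\rangle)^{\otimes a}\otimes\sW^{\otimes b}
\]
whose pole divisor $P$ is exceptional over $U'$. If $P\neq0$, take $F$ as in Lemma~\ref{lem:neg}. The bundle has a filtration with trivial quotients, so the leading term of $\tau$ yields a non-zero section of $\sO(P)|_F$. This is impossible, and so $P=0$.

Where the strict transform of $S$ meets the exceptional set, $U_1$ has coordinates $t/y^j,y,w$ for some $j\geq1$. There, $dt/t,dy/y,dw$ is a frame of $\Omega^1_{U_1}(\log\Sigma)$, and $f$ is a unit times $y^{le}$. So $dt/t,y^{-e}dy,dw$ is a frame of $\sW$ over these points, which proves the lemma.
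\end{proof}

\subsection{The slope inequality}

\begin{construction}\label{con:E}
Let $F$ be a normal projective variety, $\Gamma$ a $\bQ$-divisor with coefficients in $[0,1]$, and $M$ a line bundle. The Atiyah extension
\[
0\to\Omega^1_F\to\sA_M\to\sO_F\to0
\]
has local splittings that differ by the logarithmic differentials of the transition functions of $M$. Choose a normal finite cover $\gamma$ of $F$ such that $\gamma^*\Gamma$ is integral. On this cover, the frames of Definition~\ref{def:tensor} define a reflexive sheaf $\Omega_{F,\Gamma}$, the orbifold cotangent sheaf. Push out $\gamma^*\sA_M$ along $\gamma^*\Omega^1_F\to\Omega_{F,\Gamma}$, and let $\sE_{\Gamma,M}$ be the reflexive hull of the result. It has rank $\dim F+1$ and first Chern class $\gamma^*(K_F+\Gamma)$.

For $H$ ample on $F$, we take slopes $\mu_H$ with respect to $\gamma^*H$ and divide them by $\deg\gamma$. Maximal slopes are then independent of $\gamma$. They are additive under reflexive tensor products.
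\end{construction}

\begin{fact}\label{fact:slopes}
In Construction~\ref{con:E}, the following holds.
\begin{enumerate}
\item If $(F,\Gamma)$ is dlt and $-(K_F+\Gamma)$ is nef, then $\mu_H^{\max}(\Omega_{F,\Gamma})\leq0$. Consequently $\mu_H^{\max}(\sE_{\Gamma,M})\leq0$.
\item If $(F,\Gamma)$ is a K-semistable log Fano pair, and if $H$ and $M$ are non-zero rational multiples of $K_F+\Gamma$, then $\sE_{\Gamma,M}$ is $\mu_H$-semistable.
\end{enumerate}
\end{fact}

Item (1) is \cite[Thm.~1.6]{Ou}, which is stated for $\bQ$-factorial lc pairs. Apply it on a small $\bQ$-factorialisation, where the pull-back of $H$ is a limit of ample classes. Item (2) is due to Guenancia \cite[Thms.~5.8 and B.1]{XZ26}. It extends work of Tian, Li, Druel--Guenancia--P\u aun and Dailly.

\begin{prop}[Slope inequality]\label{prop:lead}
Let $(Y,\Delta)$ be dlt and let $S$ be a horizontal component of $\lfloor\Delta\rfloor$, with $rS$ Cartier. Let $g:Y\to Y'$ be a projective bimeromorphic morphism that contracts $S$, and let $F$ be a component of a general fibre of $S\to g(S)$. Write
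\[
K_F+\Delta_F=(K_Y+\Delta)|_F,\qquad M=\sO_Y(rS)|_F .
\]
Let $P$ be a Cartier divisor and $\tau$ a tensor of type $(a,b)$. Assume that $p\tau$ is a $\Delta$-tensor with $v_S(p\tau)=0$, for all local equations $p$ of $P$. Then there is an integer $j\geq0$ such that
\[
j\cdot\mu_H^{\max}(\sE_{\Gamma,M})+P|_F\cdot H^{\dim F-1}\geq0
\]
for every ample $H$ and every boundary $\Gamma\geq\Delta_F$. If $\dim g(S)=d$, we can take $j\geq a$.
\end{prop}

\begin{proof}
Let $q=\dim g(S)$. Extend $z_1,\dots,z_d$ to functions $w_1,\dots,w_q$ on $Y'$ that are coordinates on $g(S)$ near $g(F)$. Let $F^\circ\subseteq F$ be the locus where $Y$ and $S$ are smooth and no other component of $\Delta$ passes. On $F^\circ$ we have an exact sequence
\[
0\to\bigoplus\nolimits_{i\leq q}\sO\cdot dw_i\to\Omega^1_Y(\log S)|_{F^\circ}\to\sA_M\to0 .
\]
The local splittings of $\sA_M$ are given by $ds/s$, for local equations $s$ of $rS$.

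The restrictions of the $p\tau$ glue to a non-zero tensor on $F^\circ$ with values in $\sO(P)$. Choose a maximal set $I$ of slots such that this tensor remains non-zero when the slots in $I$ are projected to $\sA_M$. Put $j=|I|$. If $q=d$, the projection is an isomorphism in the relative slots, so $j\geq a$. By maximality, the projected tensor involves only $dw_1,\dots,dw_q$ in the remaining slots. One of its coefficients is a non-zero section $\rho$ of $\sA_M^{\otimes j}\otimes\sO(P)$ on $F^\circ$.

It suffices to show that $\gamma^*\rho$ extends in codimension one to a section of $\sE_{\Delta_F,M}^{\otimes j}\otimes\gamma^*\sO(P)$. Indeed, it then embeds $\gamma^*\sO(-P)$ into $(\sE_{\Gamma,M}^{\otimes j})^{**}$, which gives the inequality.

Since $F$ is general, every divisorial component of $F\setminus F^\circ$ passes through general points of a prime divisor $Q\subset S$ that dominates $g(S)$. At such a point, $(Y,\Delta)$ is snc or plt. Let $\wt Y\to Y$ be the local index-one cover of $S$, which is \'etale in codimension one. The preimage $\wt S$ of $S$ is Cartier and normal. So $\wt S$ and $\wt Y$ are smooth over the general point of $Q$.

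Extend the $w_i$ to functions $w_1,\dots,w_{n-2}$ on $Y$ that are coordinates on $Q$. Let $\bar y$ be an equation of $Q$ in $S$. We can choose coordinates $t,y,w$ on $\wt Y$ such that $t^r=s$, and such that $\bar y=y^k$ on $\wt S$ for some $k$. Let $\bar e$ and $e$ be the coefficients of $\{\bar y=0\}$ and $\{y=0\}$ in the differents on $S$ and on $\wt S$. The map $\wt S\to S$ is crepant, so $1-e=k(1-\bar e)$. Thus
\[
ds/s=r\,dt/t\qquad\text{and}\qquad \bar y^{-\bar e}d\bar y=k\,y^{-e}dy\quad\text{on }\wt S .
\]
By Lemma~\ref{lem:adj}, the restriction of $p\tau$ has bounded coefficients in the frame $ds/s,\ \bar y^{-\bar e}d\bar y,\ dw_i$. Omitting $dw_1,\dots,dw_q$ leaves a frame of $\sE_{\Delta_F,M}$. Hence $\gamma^*\rho$ extends.
\end{proof}

\subsection{A preliminary bound}

\begin{prop}[Poles are at most logarithmic]\label{prop:log}
Let $(Y_0,\Delta_0)$ be lc and let $\tau$ be a $\Delta_0$-tensor. Then $v_E(\tau)\geq0$ for every horizontal prime divisor $E$ on a modification of $Y_0$.
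\end{prop}

\begin{proof}
The assertion is local on $Y_0$. Choose a projective log resolution $Y_1\to Y_0$ on which $E$ appears. Let $\Delta_1$ be the strict transform of $\Delta_0$ plus the reduced exceptional divisor. We use the construction of dlt blow-ups by the analytic minimal model program \cite[Thms.~1.7 and 1.21]{Fujino}. After shrinking $Y_0$, it gives a finite sequence of flips and divisorial contractions over $Y_0$,
\[
(Y_1,\Delta_1)\dashrightarrow\dots\dashrightarrow(Y_l,\Delta_l),
\]
such that $K_{Y_l}+\Delta_l$ is the pull-back of $K_{Y_0}+\Delta_0$. These pairs are dlt, and the components of their boundaries are $\bQ$-Cartier.

We show by descending induction that $\tau$ is a $\Delta_i$-tensor for $i=l,\dots,1$. Flips do not affect this condition. It remains to treat a morphism $g:(Y,\Delta)\to(Y',g_*\Delta)$ that is either $Y_l\to Y_0$ or a divisorial contraction, assuming that $\tau$ is a $g_*\Delta$-tensor. In both cases $-(K_Y+\Delta)$ is $g$-nef, and all exceptional divisors lie in $\lfloor\Delta\rfloor$. Put
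\[
P:=\sum\nolimits_S\max\{0,-v_S(\tau)\}\cdot S,
\]
where $S$ runs through the horizontal $g$-exceptional divisors. Replacing $\tau$ by a tensor power, we may assume that $P$ is Cartier. If $P\neq0$, choose $H$, $S$ and $F$ as in Lemma~\ref{lem:neg}. The pair $(F,\Delta_F)$ is dlt and $-(K_F+\Delta_F)$ is nef. Proposition~\ref{prop:lead} and Fact~\ref{fact:slopes}(1) give $P|_F\cdot H^{\dim F-1}\geq0$, a contradiction. So $P=0$, which completes the induction.
\end{proof}

\section{Proof of the extension theorem}\label{sec:proof}

We keep the notation of Theorem~\ref{thm:main}, and write $Z=\pi(E)$, $d=\dim Z$ and $c=n-d\geq2$.

\subsection{Reduction to relative tensors}\label{ssec:red}

The vector fields tangent to $E$ form a coherent sheaf, and so do the vertical ones. Since $E$ is irreducible, an inequality of the form \eqref{eq:main} can therefore be checked over any non-empty open subset of $Z$.

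Near a smooth point of $Z$, choose functions $z_1,\dots,z_d$ on $X$ that restrict to coordinates on $Z$. This places us in Setting~\ref{set:rel}, and $E$ is horizontal. In coordinates $(t,y,z)$ at a general point of $E$, the vertical fields are generated by $t\partial_t$, $\partial_{y_j}$ and $t\partial_{z_i}$. Each field of the last kind contributes a factor $t$. Moreover, making any set of slots of $\sigma$ relative produces a $D$-tensor. To prove \eqref{eq:main} with a constant $\theta'\leq1$ in place of $\theta_E$, it thus suffices to show that
\begin{equation}\label{eq:goal}
v_E(\tau)\geq a\,\theta'\qquad\text{for every $D$-tensor $\tau\neq0$ of any type $(a,b)$.}
\end{equation}
For $\theta'=0$ this is Proposition~\ref{prop:log}. We may therefore assume that $\theta_E>0$.

Fix $0<\theta<\theta_E$ and $0<\varepsilon<1$. We will prove \eqref{eq:goal} for $\theta'=(1-\varepsilon)^c\theta$, over a suitable open subset of $Z$.

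\subsection{A family of Koll\'ar components}\label{ssec:family}

Choose a non-empty open set $U\subseteq Z_{\mathrm{reg}}$ in which $\{\Theta\geq\theta\}$ is dense. Choose a klt point $x_0\in U$ and functions $z_i$ as above, vanishing at $x_0$. Let $\sO$ be the localisation of $\sO_{X,x_0}$ at the ideal of $Z$. It is excellent of dimension $c$, and the fraction field $K$ of $\bC\{z\}$ is a coefficient field.

Let $k$ be an algebraic closure of $K$. As an abstract field, it is isomorphic to $\bC$. Let $R$ be the completion of $\sO\otimes_Kk$. The homomorphism $\sO\to R$ is regular and faithfully flat, so $(R,D)$ is klt. Apply Proposition~\ref{prop:kollar} to $(R,D)$ and $\varepsilon$. We obtain a Koll\'ar component with a boundary $\Gamma$, and positive rational numbers $A$, $V$ and $\delta>1-\varepsilon$.

The component is extracted by blowing up an ideal primary to the maximal ideal. This ideal and $\Gamma$ are defined over a finite extension of $K$, that is, over a finite branched cover of the germ $(Z,x_0)$. Blow up the same ideal over this cover. Outside a nowhere dense analytic subset of $Z$, the cover is a local isomorphism and the properties of the generic fibre persist. For K-semistability, this is the openness theorem of \cite{BLX,Xu20}.

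We thus find a point $x\in U$ with $\Theta(x)\geq\theta$ and, after shrinking $X$ around $x$, a projective morphism $g:Y\to X$ with the following properties.
\begin{enumerate}
\item[(a)] The map $g$ is an isomorphism outside $Z$. The set $S=g^{-1}(Z)$ is a $\bQ$-Cartier prime divisor with $A(S)=A$, and $-S$ is $g$-ample. The pair $(Y,\Delta)$ is plt, where $\Delta=S+g_*^{-1}D$.
\item[(b)] Every fibre $F$ of $S\to Z$ is normal of dimension $c-1$. At its general point, $Y$ is smooth, $S\to Z$ is smooth, and $\Delta=S$. With $H=-S|_F$, we have $H^{c-1}=V$. There is a boundary $\Gamma\geq\Delta_F$ such that $(F,\Gamma)$ is K-semistable and $-(K_F+\Gamma)\sim_\bQ\delta AH$.
\item[(c)] The Cartier index of $S$ at every point is at most $c^{c-1}/\bigl((\delta A)^{c-1}V\bigr)$.
\item[(d)] Put $\fa_j=g_*\sO_Y(-jS)$. The $\sO_Z$-modules $\fa_j/\fa_{j+1}$ are locally free, and the sum of their ranks over $j<\lambda$ is asymptotic to $V\lambda^c/c!$.
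\end{enumerate}
For (d), apply generic freeness to the finitely generated algebra $\bigoplus\fa_j/\fa_{j+1}$.

\subsection{Comparison with the volume density}

We claim that
\begin{equation}\label{eq:density}
\theta\leq(A/c)^c\,V .
\end{equation}
Translate the $z_i$ so that they vanish at $x$, and put $\beta=A/c$. Let $v$ be the monomial valuation along the fibre $S\cap\{z=0\}$ that has weight $1$ on $S$ and weight $\beta$ on each $z_i$. It is a multiple of a divisorial valuation centred at $x$, and $A(v)=A+d\beta=n\beta$.

The space $\sO_{X,x}/\{v\geq\lambda\}$ is spanned by the products $z^\mu f$ with $j+\beta|\mu|<\lambda$, where $f$ runs through lifts of a basis of $\fa_j/\fa_{j+1}$. By (d), the number of these products is asymptotic to $V\beta^{-d}\lambda^n/n!$. Hence
\[
n^n\theta\leq\nvol(v)\leq(n\beta)^n\,V\beta^{-d}=n^n\beta^cV,
\]
which is \eqref{eq:density}.

\subsection{The order along $S$}

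This step follows the idea of \cite[Thm.~1.6]{XZ26}. Let $\tau\neq0$ be a $D$-tensor of type $(a,b)$, and put $\kappa=v_S(\tau)$. Choose $r$ such that $rS$ is Cartier. We apply Proposition~\ref{prop:lead} to $\tau^{\otimes r}$ and $P=-\kappa rS$.

By (b) and Fact~\ref{fact:slopes}(2), the sheaf $\sE_{\Gamma,M}$ is semistable of slope $-\delta AV/c$. Since $\dim g(S)=d$, there is an integer $j\geq ra$ with $-j\delta AV/c+\kappa rV\geq0$. Therefore
\begin{equation}\label{eq:S}
\kappa\geq a\,\delta A/c\geq0 .
\end{equation}

\subsection{End of proof}

The map $\wt X\dashrightarrow Y$ is holomorphic at a general point of $E$, and sends it to a point $y\in S$. Now let $r$ be the Cartier index of $S$ at $y$, and let $s$ be a local equation of $rS$. Then $\ord_E(s)\geq1$. Near $y$, the tensor $s^{-\kappa}\tau^{\otimes r}$ is a $\Delta$-tensor. Proposition~\ref{prop:log}, applied to $(Y,\Delta)$, yields
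\[
r\,v_E(\tau)\geq\kappa\cdot\ord_E(s)\geq\kappa .
\]
Using \eqref{eq:S}, (c) and \eqref{eq:density}, we conclude that
\[
v_E(\tau)\ \geq\ a\,\frac{\delta A}{c}\cdot\frac{(\delta A)^{c-1}V}{c^{c-1}}
\ =\ a\,\delta^c\Bigl(\frac Ac\Bigr)^{c}V\ \geq\ a\,(1-\varepsilon)^c\,\theta .
\]
By Section~\ref{ssec:red}, inequality \eqref{eq:main} holds along all of $E$ with the constant $(1-\varepsilon)^c\theta$. Letting $\varepsilon\to0$ and $\theta\to\theta_E$ proves Theorem~\ref{thm:main}. \qed

\appendix

\section{Koll\'ar components of formal singularities}\label{sec:app}

\subsection{Statement}

Let $k$ be a field isomorphic to $\bC$. Let $(R,\fm)$ be a complete normal local $k$-algebra of dimension $c\geq2$ with residue field $k$. Let $D$ be an effective $\bQ$-divisor such that $K_R+D$ is $\bQ$-Cartier.

Consider a projective birational morphism $g:Y\to\Spec R$ that is an isomorphism away from the closed point, and whose closed fibre is supported on a prime divisor $S$. One calls $S$ a \emph{Koll\'ar component} if $-S$ is $\bQ$-Cartier and ample and $(Y,S+g_*^{-1}D)$ is plt with anti-ample log canonical class. In that case $(R,D)$ is klt. We write $A=A(S)$, $H=-S|_S$ and $V=H^{c-1}$, and denote the different by $\Delta_S$. Then
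\[
-(K_S+\Delta_S)\sim_\bQ AH,\qquad \nvol(\ord_S)=A^cV .
\]

\begin{prop}\label{prop:kollar}
Let $(R,D)$ be klt and $0<\varepsilon<1$. Then there exist a Koll\'ar component $S\subset Y$, a rational number $\delta\in(1-\varepsilon,1]$ and a $\bQ$-divisor $\Gamma\geq\Delta_S$ such that the following holds.
\begin{enumerate}
\item The pair $(S,\Gamma)$ is K-semistable log Fano, and $-(K_S+\Gamma)\sim_\bQ\delta AH$.
\item The Cartier index of $S$ at every point of $Y$ is at most $c^{c-1}/\bigl((\delta A)^{c-1}V\bigr)$.
\end{enumerate}
\end{prop}

For algebraic singularities, (1) is contained in \cite{XZ26}. The proof of (2) is modelled on the bound for Cartier indices on K-semistable Fano varieties in \cite{XZ21}.

Let $v$ be a valuation centred at $\fm$, with value group $\mathbb Z$, whose graded ring is finitely generated and normal of dimension $c$. Its extended Rees algebra degenerates $(R,D)$ to a pair $(C,D_C)$ with $C=\Spec\gr_vR$. We call this pair, together with its grading, the \emph{cone of $v$}. Its volume is always taken at the vertex.

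\begin{fact}\label{fact:kollar}
In this setting, the following holds.
\begin{enumerate}
\item If $(R,D)$ is klt, then it has a Koll\'ar component.
\item A valuation as above belongs to a Koll\'ar component $S$ if and only if its cone is klt. The cone is then the orbifold cone over $(S,\Delta_S)$ polarised by $H$.
\item In this case, $\nvol(C,D_C)\leq\nvol(R,D)\leq A^cV$.
\end{enumerate}
\end{fact}

These facts are standard; see \cite[Lem.~1]{Xu14} and \cite{LX20}. For (1), one uses tie-breaking to create a single lc place over $\fm$, and extracts it. Item (2) is inversion of adjunction. Item (3) holds because passing to initial ideals preserves colengths and, by inversion of adjunction, does not increase log canonical thresholds. The tools involved are resolution, Bertini theorems, Kawamata--Viehweg vanishing and the relative minimal model program with scaling. Over complete local $\bQ$-algebras they are provided by \cite{Temkin,Murayama,LM}.

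\subsection{Algebraic singularities}

We say that $S$ has \emph{size at most $L$} if $\gr_{\ord_S}R$ has a homogeneous presentation whose generators and relations have degree at most $L\cdot\ord_S(\fm)$. We call $S$ \emph{$\eta$-good} if
\[
\nvol(C,D_C)\geq e^{-\eta}A^cV .
\]
Both conditions depend only on the cone.

\begin{lem}\label{lem:alg}
Given $c,l\in\mathbb N$ and $\nu>0$, there is an integer $L$ with the following property. Let $(R,D)$ be the completion of an algebraic klt singularity of dimension $c$, with $lD$ integral and $\nvol(R,D)\geq\nu$. Then for every $\eta>0$, it has an $\eta$-good Koll\'ar component of size at most $L$.
\end{lem}

\begin{proof}
By the stable degeneration theorem \cite[Thm.~1.2]{XZ25}, the normalised volume has a unique minimiser up to scaling. It degenerates the singularity to a K-semistable log Fano cone $(C,D_C;\xi)$ of the same volume. Rational Reeb vectors close to $\xi$, in the torus generated by $\xi$, come from Koll\'ar components with the same degeneration $(C,D_C)$; see \cite{LX18} and \cite[Sect.~2]{XZ26}. The normalised volume is continuous on the Reeb cone, so these components are $\eta$-good when their Reeb vectors are close enough to $\xi$.

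By \cite[Thm.~1.1]{XZ24}, the cones $(C,D_C)$ that occur are fibres of finitely many $\bQ$-Gorenstein families with fibrewise good torus action. After stratifying the bases, we may assume that each family has a connected base and a fixed homogeneous presentation. Within a family, the dimensions of the weight spaces are constant, and so is the weight of a generator of a Cartier multiple of $K_C+D_C$. Hence the normalised volume function on the Reeb cone does not depend on the fibre. By uniqueness of the minimiser, only finitely many $\xi$ occur up to scaling. Near these vectors, the ratios between the degrees of all generators and relations are bounded. This bounds the size.
\end{proof}

\subsection{Approximation by algebraic singularities}

\begin{lem}\label{lem:good}
If $(R,D)$ is klt, then it has an $\eta$-good Koll\'ar component for every $\eta>0$.
\end{lem}

\begin{proof}
\emph{Step 1: an algebraic ambient space.}
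The ring $R$ degenerates to a klt cone and is therefore Cohen--Macaulay. So it is finite and free over a subring $N=k[[x_1,\dots,x_c]]$. Choose $l$ such that $lD$ is integral and $l(K_R+D)\sim0$. Then $lD$ is the divisor of a homomorphism $\varphi:\omega_R^{\otimes l}\to R$, where $\omega_R=\operatorname{Hom}_N(R,N)$.

By Popescu's theorem \cite{Popescu}, $N$ is a filtered colimit of smooth $k[x]$-algebras. For one of them, say $N'$, the algebra $R$ descends to a finite free $N'$-algebra $B'$, and $\varphi$ descends to a $B'$-linear map $\operatorname{Hom}_{N'}(B',N')^{\otimes l}\to B'$. Let $(B,\fm_B)$ be the completion of $B'$ at the image of the closed point of $\Spec R$.

The completion of $N'$ surjects onto $N$, with kernel generated by part $h=(h_1,\dots,h_s)$ of a regular system of parameters. Thus $h$ is a regular sequence in $B$ and $B/(h)=R$. In particular, $B$ is normal. The descended homomorphism defines an algebraic divisor $D_B\geq0$ with $l(K_B+D_B)\sim0$, which restricts to $D$.

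Choose $f\in B$ that vanishes on the support of $D_B$ and is non-zero in $R$. Choose $q\geq2$ with $f\notin(h)+\fm_B^q$.

\emph{Step 2: transfer of Koll\'ar components.}
Let $L\in\mathbb N$, let $h'\equiv h\pmod{\fm_B^{qL+1}}$, and put $R'=B/(h')$. We claim the following. If one of the rings $R$ and $R'$, with the restriction of $D_B$, is klt of dimension $c$ and has a Koll\'ar component of size at most $L$, then the other is klt and has a Koll\'ar component with the same cone. Since $f\notin(h')+\fm_B^q$, the situation is symmetric. We may thus assume that the given component $S$ belongs to $R$.

Put $v=\ord_S$ and $\lambda=qL\,v(\fm)$. Choose a presentation $G:=\gr_vR=k[y]/(F_i)$ as in the definition of size, and lift the $y_j$ to $B$. An element of $R$ of valuation at least $j$ is a power series in the $y$'s whose monomials have weight at least $j$. Since $f\notin\fm^q$, it follows that $v(f)<\lambda$.

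Filter $B$ by means of the surjection $k[[y,u_1,\dots,u_s]]\to B$, $u_i\mapsto h_i$, where the $u_i$ have weight $\lambda$. As $\deg F_i<\lambda$, each $F_i$ is the initial form of an element of the kernel. So $G[u]$ surjects onto $\gr B$. Both rings have dimension $c+s$, and $G[u]$ is a domain. Hence $\gr B=G[u]$.

Elements of $\fm_B^{qL+1}$ have weight greater than $\lambda$, so the initial form of $h'_i$ is $u_i$. The $u_i$ form a regular sequence, and therefore $\gr R'=G$. It follows that $R'$ is a normal domain of dimension $c$, and that its filtration comes from a valuation.

It remains to compare the boundaries. The Rees degeneration of $B$ has central fibre $C\times\mathbb A^s$. It contains the Rees degenerations of $R$ and $R'$, and both have central fibre $C\times\{0\}$. Let $\mathcal D$ be the closure of $D_B\times\mathbb G_m$. The weight of $f$ is less than $\lambda$, so its initial form is a non-zero element of $G$. Hence $\mathcal D$ does not contain $C\times\{0\}$. In particular, $D_B$ restricts to a divisor $D'$ on $\Spec R'$, and $l(K_{R'}+D')\sim0$ by adjunction.

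Along the regular locus of $C\times\{0\}$ the total space is regular, so $\mathcal D$ is $\bQ$-Cartier there. Its restrictions to the two degenerations have no component in the central fibre. Consequently both $D$ and $D'$ degenerate to $\mathcal D|_{C\times\{0\}}$. The claim now follows from Fact~\ref{fact:kollar}(2).

\emph{Step 3: conclusion.}
Take any Koll\'ar component of $(R,D)$, and let $\nu>0$ be the volume of its cone. Let $L$ bound both its size and the constant of Lemma~\ref{lem:alg} for $c,l,\nu$. Choose $h'$ as in Step 2, with entries in $B'$. Then $(R',D')$ is the completion of an algebraic singularity. By Step 2 and Fact~\ref{fact:kollar}(3), it is klt of volume at least $\nu$. It therefore has an $\eta$-good component of size at most $L$. Step 2 transfers this component to $(R,D)$.
\end{proof}

\begin{rem}\label{rem:bounds}
Algebraic klt singularities of dimension $c$ have volume in $(0,c^c]$, by \cite{Li18} and \cite[Lem.~A.1]{LiuXu}. Fact~\ref{fact:kollar}(3) and Lemma~\ref{lem:good} extend these bounds to every klt pair $(R,D)$.
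\end{rem}

\subsection{Proof of Proposition~\ref{prop:kollar}}

Let $S$ be $\eta$-good. We first estimate the stability threshold $\delta(S,\Delta_S)$. Let $P$ be a prime divisor over $S$, with log discrepancy $A_P$ for $(S,\Delta_S)$. Let $\mu$ be the limit distribution of the normalised vanishing orders along $P$ of the sections of multiples of $-(K_S+\Delta_S)$, and let $\lambda_P$ be its mean. By \cite{BJ}, the probability measure $\mu$ is supported in $[0,c\lambda_P]$, and $\delta(S,\Delta_S)=\inf_PA_P/\lambda_P$.

For $t\geq0$, consider the invariant valuation on the cone that assigns to a section $f$ of $jH$ the value $j/A+t\ord_P(f)$. As in \cite{Li17}, it has log discrepancy $1+tA_P$ and volume $A^cV\int(1+t\lambda)^{-c}\,d\mu(\lambda)$. Put $\rho=A_P/\lambda_P$ and $u=t\lambda_P$. Since $(1+x)^{-c}\leq1-cx+c^2x^2$ for $x\geq0$, we obtain
\[
e^{-\eta}\leq(1+\rho u)^c\,(1-cu+c^3u^2)\leq\exp\bigl(-c(1-\rho)u+c^3u^2\bigr).
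\]
If $\rho<1$, the choice $u=(1-\rho)/(2c^2)$ gives $(1-\rho)^2\leq4c\eta$. For small $\eta$, we therefore have
\[
\delta:=\min\{1,\delta(S,\Delta_S)\}>1-\varepsilon .
\]
If $\delta=1$, take $\Gamma=\Delta_S$. Otherwise, $\delta$ is rational by \cite{LXZ}. By \cite[Thm.~1.8]{LXZ}, there is an effective $\bQ$-divisor $\Gamma'\sim_\bQ-(K_S+\Delta_S)$ such that $\Gamma=\Delta_S+(1-\delta)\Gamma'$ makes $(S,\Gamma)$ K-semistable. This proves (1).

For (2), let $y\in S$ be a closed point at which $S$ has Cartier index $r$. The index-one cover $\wt Y\to Y$ near $y$ is cyclic of degree $r$ and \'etale in codimension one. It has a single point $\tilde y$ over $y$. The pulled-back pair is plt, so the preimage $\wt S$ of $S$ is normal. Thus $\wt S\to S$ is a cyclic cover of degree $r$ between algebraic singularities. It is crepant for the differents. Since $\Gamma\geq\Delta_S$, the crepant pull-back $\wt\Gamma$ of $\Gamma$ is effective. The finite degree formula \cite[Thm.~1.3]{XZ21} and the bound of \cite[Lem.~A.1]{LiuXu} give
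\[
r\cdot\nvol(y,S,\Gamma)=\nvol(\tilde y,\wt S,\wt\Gamma)\leq(c-1)^{c-1}.
\]
Finally, the local-to-global volume inequality for K-semistable pairs, \cite{Liu} and \cite[Prop.~4.6]{LL}, gives the first inequality in
\[
(\delta A)^{c-1}V=(-K_S-\Gamma)^{c-1}\leq\Bigl(\frac c{c-1}\Bigr)^{c-1}\nvol(y,S,\Gamma)\leq\frac{c^{c-1}}r .
\]
This proves (2). \qed

\begin{thebibliography}{BCHM10}

\bibitem[ADW23]{ADW} Y.~D. Asega, B.~De Oliveira, M.~Weiss, \emph{Surface quotient singularities and bigness of the cotangent bundle: Part II}, arXiv:2312.03190.

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BJ20]{BJ} H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem[BL21]{BL} H.~Blum, Y.~Liu, \emph{The normalized volume of a singularity is lower semicontinuous}, J. Eur. Math. Soc. 23 (2021).

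\bibitem[BLX22]{BLX} H.~Blum, Y.~Liu, C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. 171 (2022).

\bibitem[CP19]{CP} F.~Campana, M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[Fuj22]{Fujino} O.~Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

\bibitem[GKKP11]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs, T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).

\bibitem[GKP14]{GKP} D.~Greb, S.~Kebekus, T.~Peternell, \emph{Reflexive differential forms on singular spaces -- Geometry and Cohomology}, J. Reine Angew. Math. 697 (2014).

\bibitem[Han26]{Han} J.~Han, \emph{A sharp inequality between local volumes and minimal log discrepancies}, arXiv:2608.16726.

\bibitem[KRT26]{KRT} S.~Kebekus, E.~Rousseau, F.~Touzet, \emph{Irregularities of special $\mathcal C$-pairs}, arXiv:2601.07318.

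\bibitem[KS21]{KS} S.~Kebekus, C.~Schnell, \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. 34 (2021).

\bibitem[Li17]{Li17} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. 166 (2017).

\bibitem[Li18]{Li18} C.~Li, \emph{Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).

\bibitem[LL19]{LL} C.~Li, Y.~Liu, \emph{K\"ahler--Einstein metrics and volume minimization}, Adv. Math. 341 (2019).

\bibitem[LX18]{LX18} C.~Li, C.~Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

\bibitem[LX20]{LX20} C.~Li, C.~Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Liu18]{Liu} Y.~Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. 154 (2018).

\bibitem[LiuX19]{LiuXu} Y.~Liu, C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).

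\bibitem[LXZ22]{LXZ} Y.~Liu, C.~Xu, Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. 196 (2022).

\bibitem[LM22]{LM} S.~Lyu, T.~Murayama, \emph{The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero}, arXiv:2209.08732.

\bibitem[Mur21]{Murayama} T.~Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, arXiv:2101.10397.

\bibitem[Nun24]{Nunez} P.~N\'u\~nez, \emph{Extension of adapted differentials on klt orbifolds}, arXiv:2411.17268.

\bibitem[Ou23]{Ou} W.~Ou, \emph{On generic nefness of tangent sheaves}, Math. Z. 304 (2023); arXiv:1703.03175.

\bibitem[Par23]{Park} S.~G. Park, \emph{Du Bois complex and extension of forms beyond rational singularities}, arXiv:2311.15159.

\bibitem[Pop86]{Popescu} D.~Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. 104 (1986).

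\bibitem[Tem08]{Temkin} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. 219 (2008).

\bibitem[Xu14]{Xu14} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).

\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

\bibitem[XZ21]{XZ21} C.~Xu, Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem[XZ24]{XZ24} C.~Xu, Z.~Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.

\bibitem[XZ25]{XZ25} C.~Xu, Z.~Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).

\bibitem[XZ26]{XZ26} C.~Xu, Z.~Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H.~Guenancia, arXiv:2606.02401.

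\end{thebibliography}

\end{document}
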